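# Complete entropy factorization for high-temperature quantum Gibbs states on arbitrary interaction graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relative entropy to a high-temperature quantum Gibbs state is bounded by a constant times the sum of the single-site conditional relative entropies. The constant tends to 1 at infinite temperature. The Hamiltonian need not be commuting, no geometry or degree bound is assumed, and the input may be entangled with any reference system. We deduce size-independent complete modified logarithmic Sobolev inequalities for the heat-bath and Chen–Kastoryano–Gilyén samplers. For general noncommuting Hamiltonians these statements were known only in one dimension. The proof adapts Marton's interpolation by a contracting Gibbs sampler.

## 1. Introduction

Let $\Lambda=\{1,\dots,n\}$ be a set of sites of dimension $q$, let $\sigma$ be a faithful state on $\Lambda$, and let $R$ be a finite-dimensional reference system. Operators and channels on $\Lambda$ are extended by the identity on $R$. Write
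$$D(\rho\|\sigma)=\operatorname{Tr}\rho(\log\rho-\log\sigma),\qquad E_UZ=q^{-|U|}\,1_U\otimes\operatorname{Tr}_UZ .$$
The conditional relative entropy [CLP] of a positive operator $\rho$ on $\Lambda R$ is
$$D_i(\rho\|\sigma)=D(\rho\|\sigma)-D(E_i\rho\|E_i\sigma)\ge0 .$$

We say that $\sigma$ satisfies *complete entropy factorization* with constant $\Theta$ if
$$D(\rho\|\sigma\otimes\rho_R)\le\Theta\sum_iD_i(\rho\|\sigma)\tag{1}$$
for every $R$ and every state $\rho$ on $\Lambda R$. A Lindbladian $\mathcal L$ satisfies the *complete modified logarithmic Sobolev inequality* (CMLSI) with rate $\alpha$ if, for all such $R,\rho$ and all $t\ge0$,
$$D(e^{t\mathcal L}\rho\|\sigma\otimes\rho_R)\le e^{-\alpha t}D(\rho\|\sigma\otimes\rho_R).$$
The ordinary MLSI is the case of trivial $R$. The problem is whether these inequalities hold for noncommuting Gibbs states at high temperature, with constants independent of $n$.

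### Previous results

For classical weakly dependent measures, entropy factorization is due to Caputo, Menz and Tetali [CMT] and to Marton [M2]. For quantum product states, (1) holds with $\Theta=1$ by strong subadditivity; see [CLP]. For noncommuting Hamiltonians, the best results I know are the following.

- **One dimension.** Gao, Guo and Wang [GGW] prove (1) for finite-range chains at every temperature. They also prove the CMLSI for the heat-bath and Chen–Kastoryano–Gilyén (CKG) samplers. Capel, Pérez-García and Scandi [CPS] had obtained a heat-bath MLSI rate of order $1/\log n$.
- **Higher dimensions.** Chen, Ding and Lu [CDL] prove the ordinary MLSI for the Gaussian CKG sampler at high temperature, for finite-range interactions on lattice boxes. Their threshold and rate depend on the dimension and the range.
- **All-to-all interactions.** Bergamaschi [Be] proves fast mixing, and Bertoni and De Palma [BD] prove rapid mixing. The latter uses the quantum Wasserstein distance, as does the quantum Dobrushin condition of [BLMT].

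### New results

A *string* $Q$ is a tensor product of single-site Weyl unitaries (Pauli matrices if $q=2$). We write $k\in Q$ if $Q$ is nontrivial at $k$, and $|Q|$ for the number of such sites. Absorb the inverse temperature into the Hamiltonian:
$$H=H^*=\sum_{1\le|Q|\le\kappa}h_QQ,\qquad \sigma=\frac{e^{-H}}{\operatorname{Tr}e^{-H}},\qquad J_{ik}=\sum_{Q\ni i,k}|h_Q|,\qquad \eta=\max_iJ_{ii}.$$
If $H=\beta\sum_SH_S$, with $H_S$ supported on a set $S$ of at most $\kappa$ sites, then $J_{ik}\le q^\kappa\beta\sum_{S\ni i,k}\|H_S\|$. So small $\eta$ is the usual high-temperature condition.

There are $\eta_0>0$ and $C<\infty$, **depending only on $q$ and $\kappa$**, such that the following three theorems hold whenever $\eta\le\eta_0$.

**Theorem 1.** *The state $\sigma$ satisfies (1) with $\Theta=1+C\eta\log(1/\eta)$.*

The limit $\Theta\to1$ is sharp, as product inputs at $H=0$ show.

Put $B(t)=e^{\mathrm itH}Be^{-\mathrm itH}$. The CKG generator is
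$$\mathcal L\rho=-\mathrm i[H',\rho]+\sum_P\int_{\mathbb R}\gamma(\nu)\Big(P_\nu\rho P_\nu^*-\tfrac12\{P_\nu^*P_\nu,\rho\}\Big)d\nu,\qquad P_\nu=\frac{(2/\pi)^{1/4}}{\sqrt{2\pi}}\int_{\mathbb R} e^{-t^2-\mathrm i\nu t}P(t)\,dt.$$
Here $P$ runs over the nonidentity single-site Weyl unitaries. The sum is unchanged by a unitary change of this single-site basis. The weight $\gamma(\nu)$ is Gaussian, $e^{-(\nu+1)^2/2}$, or Metropolis, $e^{-\max(\nu+1/2,0)}$. All we need about the Hermitian operator $H'$ is that it makes $\mathcal L\sigma=0$ [CKG, Theorem I.1].

**Theorem 2.** *(a) Let $\Phi_i$ be any channel that fixes $\sigma$ and consists of $\operatorname{Tr}_i$ followed by a channel, for example the Petz heat-bath update. Then $\sum_i(\Phi_i-\mathrm{id})$ satisfies the CMLSI with rate $1/\Theta$.*

*(b) Both CKG generators satisfy the CMLSI with rate $1/C$.*

Since $D(\rho\|\sigma\otimes\rho_R)=O(n)$, Pinsker's inequality gives mixing to accuracy $\delta$ in diamond norm in time $O(\log(n/\delta))$.

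**Theorem 3.** *For all disjoint $A,A',B\subseteq\Lambda$, the conditional mutual information satisfies*
$$I(A:A'|B)_\sigma\le\sum_{i\in A,\;k\in A'}\ \sum_{r\ge1}C^r(J^r)_{ik}.$$

To my knowledge, Theorems 1 and 2 are new already for nearest-neighbour Hamiltonians on $\mathbb Z^2$. For general power-law or mean-field interactions, even the ordinary MLSI is new.

Theorem 3 is a by-product. It extends the uniform Markov property of Kim, Yang and Lee [KYL] beyond finite range; see [RSCA, Y] for earlier long-range bounds.

### Method

Marton [M1] compares a distribution with a Gibbs measure by running a Gibbs sampler. She charges each step to a conditional relative entropy through a local inequality, and sums the steps by a Dobrushin-type contraction. We follow this plan with the update
$$\rho\mapsto(E_i\rho)(E_i\sigma)^{-1}\sigma,$$
a form of the Belavkin–Staszewski recovery map [BC]. This update is not positive, but it is linear and quasi-local.

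Section 3 proves the local inequality: the squared size of one step is essentially $D_i$. Section 4 runs the sampler. The main result is an approximate strong subadditivity, Theorem 5.

The resolvent formulas we use go back to Kosaki [Ko] and Lesniewski–Ruskai [LR]. Comparison of weighted norms is used in [GR], and absorption of quasi-local errors into conditional entropies is used in [GGW].

## 2. A Dobrushin condition

From now on $C$ denotes constants depending only on $q$, and also on $\kappa$ when $H$ is involved. The parameters $\varepsilon$ and $\eta$ are assumed sufficiently small in terms of these. Inequalities between vectors or matrices indexed by sites are entrywise.

Strings form a basis, closed under products and adjoints up to phases. We have $E_iZ=q^{-2}\sum_PPZP^*$, summed over all Weyl unitaries at $i$. In particular $\tau\le q^2E_i\tau$ for $\tau\ge0$.

For an operator $b=\sum_Q\hat b(Q)Q$ on $\Lambda$, put
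$$\|b\|_*=\sum_Q2^{|Q|}|\hat b(Q)|,\qquad |b|_k=\sum_{Q\ni k}2^{|Q|}|\hat b(Q)|.$$
The norm $\|\cdot\|_*$ is submultiplicative and dominates the operator norm. Moreover,
$$|bb'|_k\le|b|_k\|b'\|_*+\|b\|_*|b'|_k.\tag{2}$$

For any faithful state $\sigma$, define
$$c_i=c_i(\sigma)=(E_i\sigma)^{-1}\sigma-1.$$
An *influence matrix of size $\varepsilon$* for $\sigma$ is a matrix $m$ with $m_{ik}\ge|c_i|_k$ whose row and column sums are at most $\varepsilon$.

Since $E_ic_i=0$, every string in $c_i$ contains $i$. Hence $\|c_i\|_*\le m_{ii}$. The operator $(E_i\sigma)^{-1/2}\sigma(E_i\sigma)^{-1/2}$ is similar to $1+c_i$. For $\varepsilon\le1/3$ this gives
$$(1-m_{ii})E_i\sigma\le\sigma\le(1+m_{ii})E_i\sigma,\qquad Q^*\sigma Q\le2^{|Q|}\sigma.\tag{3}$$
The second bound follows from the first, one site at a time.

Call a matrix $\sum_{r\ge1}p_rm^r$ with $0\le p_r\le C^r$ an *$m$-series*. Its row and column sums are at most $C\varepsilon$. Sums, products, constant multiples and compositions of such series are again $m$-series. The same applies to $J$, whose row and column sums are at most $\kappa\eta$.

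Write $B^\sigma=\sigma^{-1}B\sigma$.

**Lemma 4.** *The Gibbs state has an influence matrix $K$ that is a $J$-series. Moreover, $\|P^\sigma\|_*\le3$ and $|P^\sigma|_k\le2\delta_{ik}+K_{ik}$ for each Weyl unitary $P$ at $i$.*

*Proof.* Expand $P^\sigma-P=\sum_{r\ge1}\operatorname{ad}_H^r(P)/r!$ into nested commutators with strings $Q_1,\dots,Q_r$. A term vanishes unless each $Q_l$ meets one of $Q_0=P,Q_1,\dots,Q_{l-1}$. Choose such a parent for each $l$; there are $r!$ possible parent maps.

A nonzero term of $\operatorname{ad}_H^r(P)$ has $\|\cdot\|_*$-norm at most $2^{(\kappa+1)r}\prod_l|h_{Q_l}|$. It contributes to $|\cdot|_k$ only if $k\in Q_l$ for some $l\ge1$.

Fix the parent map and $l$, and let $p$ be the depth of $l$ in the resulting tree. Summing over the strings off the path from $0$ to $l$, leaves first, gives at most $(\kappa\eta)^{r-p}$. Summing along the path gives at most $(J^p)_{ik}$. Therefore
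$$|P^\sigma-P|_k\le K'_{ik}:=\sum_{r\ge1}r\,2^{(\kappa+1)r}\sum_{p=1}^r(\kappa\eta)^{r-p}(J^p)_{ik},$$
and $K'$ is a $J$-series. For $k=i$ every term has been counted, because $i\in Q_1$. So also $\|P^\sigma-P\|_*\le K'_{ii}$.

Now $(1+c_i)^{-1}=1+b$ with $b=q^{-2}\sum_P(P^\sigma-P)P^*$. We have $\|b\|_*\le1/2$ and $|b|_k\le4K'_{ik}$. Applying (2) to $c_i=\sum_{p\ge1}(-b)^p$ gives $|c_i|_k\le4|b|_k$. Take $K=16K'$. ∎

**Theorem 5.** *There is $C=C(q)$ with the following property. Let $\sigma$ be any faithful state with an influence matrix $m$ of size $\varepsilon$. Let $0<t\le1$ and $\ell=\log(e/t)$, and suppose $C\ell\varepsilon\le1/2$. Then for every state $\rho$ on $\Lambda R$, every $U\subseteq\Lambda$ and every $i$,*
$$D_i(E_U\rho\|E_U\sigma)\le(1+t)\sum_k\big[(1-C\ell m)^{-1}\big]_{ik}\,D_k(\rho\|\sigma).$$

It is essential that the matrix on the right does not depend on $U$.

## 3. The local inequality

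In this section $\sigma$ has an influence matrix $m$ of size $\varepsilon$, and $\rho>0$ has arbitrary trace. Our theorems extend to singular $\rho$ by continuity. Write $d_i=D_i(\rho\|\sigma)$ and $d(Q)=\sum_{k\in Q}d_k$.

### 3.1 A quadratic form

Let $\mathsf L_\tau$ and $\mathsf R_\tau$ denote left and right multiplication by $\tau$, and let $\langle X,Y\rangle=\operatorname{Tr}X^*Y$. For $\tau_1,\tau_2>0$ put
$$\chi(X;\tau_1,\tau_2)=\int_0^\infty\operatorname{Tr}X^*(1+s\tau_1)^{-2}X(1+s\tau_2)^{-1}\,ds=\int_0^1v\,\big\langle X,(v\mathsf L_{\tau_1}+(1-v)\mathsf R_{\tau_2})^{-1}X\big\rangle\,dv.$$
To see the equality, pass to eigenbases and substitute $v=(1+s\lambda)^{-1}$ for each eigenvalue $\lambda$ of $\tau_1$. The last inner product equals
$$\max_Z\big\{2\operatorname{Re}\langle Z,X\rangle-v\operatorname{Tr}\tau_1ZZ^*-(1-v)\operatorname{Tr}\tau_2Z^*Z\big\}.$$
We use four consequences of these formulas.

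- **(χ1)** $\chi$ is a positive quadratic form in $X$ and is nonincreasing in $\tau_1,\tau_2$. Scaling both weights by $\lambda$ divides it by $\lambda$.
- **(χ2)** $\chi$ is subadditive in the triple $(X,\tau_1,\tau_2)$, and jointly convex.
- **(χ3)** For unitaries $W_1,W_2$, we have $\chi(W_1^*XW_2;W_1^*\tau_1W_1,W_2^*\tau_2W_2)=\chi(X;\tau_1,\tau_2)$. By convexity, applying $E_U$ to all three arguments does not increase $\chi$.
- **(χ4)** $\chi(\tau_1b;\tau_1,\tau_2)\le\|b\|^2\operatorname{Tr}\tau_1$. If $\operatorname{Tr}\tau_1=\operatorname{Tr}\tau_2$, then $\chi(\tau_2-\tau_1;\tau_1,\tau_2)=D(\tau_2\|\tau_1)$.

For the first part of (χ4), drop $\mathsf R_{\tau_2}$. The second part is Taylor's formula for $u\log u$, applied to each pair of eigenvalues.

### 3.2 Resolvents

For $s>0$ define
$$G_s=s^{-1}\mathsf L_\sigma+\mathsf R_\rho,\qquad x_s=G_s^{-1}\rho,\qquad y_s=1-x_s .$$
If $\sigma=\sum_\lambda\lambda\Pi_\lambda$ is the spectral decomposition, then
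$$\sigma x_s=s\,y_s\rho,\qquad y_s=\sum_\lambda\Pi_\lambda(1+s\rho/\lambda)^{-1}.\tag{4}$$
We often omit the index $s$. For a family $Z=(Z_s)$ put
$$\|Z\|_\sigma^2=\int_0^\infty\operatorname{Tr}Z^*\sigma Z\,\frac{ds}{s^2},\qquad \|Z\|_\rho^2=\int_0^\infty\operatorname{Tr}Z^*Z\rho\,\frac{ds}s,\qquad \|Z\|_-^2=\int_0^\infty\langle Z,G^{-1}Z\rangle\frac{ds}s .$$
By Cauchy–Schwarz,
$$\|s^{-1}\sigma Z+Z'\rho\|_-^2\le\|Z\|_\sigma^2+\|Z'\|_\rho^2.\tag{5}$$

Insert (4) and substitute $s=\lambda u$ in the summand with index $\lambda$. Since $\sum_\lambda\Pi_\lambda=1$, we obtain
$$\int_0^\infty x^*\sigma x\,\frac{ds}{s^2}=\int_0^\infty\rho^2(1+u\rho)^{-2}du=\rho,\tag{6}$$
$$\int_0^\infty\big\langle yX,(s^{-1}\mathsf L_\sigma+\mathsf R_\tau)^{-1}yX\big\rangle\frac{ds}s=\chi(X;\rho,\tau)\qquad(\tau>0).\tag{7}$$
Also, $\langle x,Gx\rangle=\operatorname{Tr}\rho x$, and as $T\to\infty$,
$$\int_0^T\langle x,Gx\rangle\frac{ds}s=\sum_\lambda\operatorname{Tr}\Pi_\lambda\rho\log(1+T\rho/\lambda)=(\operatorname{Tr}\rho)\log T+D(\rho\|\sigma)+o(1).\tag{8}$$

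Fix a site $i$, and let primes denote the objects built from $\rho'=E_i\rho$ and $\sigma'=E_i\sigma$. The operator $x'$ acts trivially at $i$, so
$$\langle x',Gx\rangle=\langle x',Gx'\rangle=\langle x',G'x'\rangle .$$
With $\xi_i=x-x'$, formula (8) therefore gives
$$d_i=\|\xi_i\|_\sigma^2+\|\xi_i\|_\rho^2=\|G\xi_i\|_-^2.\tag{9}$$

For an operator $B$ on $\Lambda$, define $\mathcal E(B)=\|[B,x]\|_\sigma^2$.

**Lemma 6.** *(a) For a string $Q$ with single-site factors $Q_k$,*
$$\mathcal E(Q)\le2^{|Q|}\sum_{k\in Q}\mathcal E(Q_k)\le6\cdot2^{|Q|}d(Q).$$

*(b) If $W$ is unitary and $W^*\sigma W\le\lambda\sigma$, then $W^*\rho W\le2\lambda(\rho+\omega)$ for some $\omega\ge0$ with $\operatorname{Tr}\omega=\mathcal E(W)/\lambda$.*

*Proof.* (a) Right multiplication by a unitary preserves $\|\cdot\|_\sigma$. By (3), left multiplication by a string on $r$ sites has norm at most $2^{r/2}$. The Leibniz rule and Cauchy–Schwarz give the first inequality. For the second, $[Q_k,x]=[Q_k,\xi_k]$, so $\mathcal E(Q_k)\le(1+\sqrt2)^2d_k$ by (9).

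(b) Use $xW=Wx-[W,x]$ in (6):
$$W^*\rho W=\int(xW)^*\sigma(xW)\frac{ds}{s^2}\le2\lambda\rho+2\int[W,x]^*\sigma[W,x]\frac{ds}{s^2}.\qquad∎$$

### 3.3 The size of one step

The increment of one update, and its squared size, are
$$X_i=X_i(\rho)=\rho-(E_i\rho)(1+c_i),\qquad a_i=\chi(X_i;E_i\rho,\rho).$$
Note that $X_i$ is linear in $\rho$ and that $X_i(\sigma)=0$.

**Lemma 7 (local inequality).** $|a_i-d_i|\le C(md)_i$.

*Proof.* From $\sigma=\sigma'(1+c_i)$ and $\sigma'x'=sy'\rho'$ we get
$$s^{-1}\sigma x'=y'\rho'(1+c_i)+s^{-1}\sigma'[c_i,x'].$$
Since $G\xi_i=\rho-s^{-1}\sigma x'-x'\rho$, it follows that
$$G\xi_i=y'X_i-s^{-1}\sigma'[c_i,x'].\tag{10}$$
The error term is weighted by $\sigma'$ rather than $\rho$. This is why no regularity of $\rho$ is needed.

Put $\theta=m_{ii}$. For $Q\ni i$, Lemma 6(a) and (9) give
$$\|[Q,x']\|_\sigma\le\|[Q,x]\|_\sigma+\|[Q,\xi_i]\|_\sigma\le5\cdot2^{|Q|/2}d(Q)^{1/2}.$$
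Expanding $c_i$ in strings and using Cauchy–Schwarz, we get $\|[c_i,x']\|_\sigma^2\le25\,\theta\,(md)_i$. Since $\|\sigma^{-1/2}\sigma'\sigma^{-1/2}\|\le3/2$, equations (5), (9) and (10) imply
$$\big|\,\|y'X_i\|_--\sqrt{d_i}\,\big|\le8\sqrt{\theta\,(md)_i}.$$
As $\theta d_i\le(md)_i$, this yields $\big|\,\|y'X_i\|_-^2-d_i\big|\le C(md)_i$.

Finally, by (3), $G$ lies between $1-\theta$ and $1+\theta$ times $s^{-1}\mathsf L_{\sigma'}+\mathsf R_\rho$. Formula (7) for the primed pair then gives $\big|a_i-\|y'X_i\|_-^2\big|\le\theta\|y'X_i\|_-^2\le C(md)_i$. ∎

The next lemma lets us enlarge the weights in $a_i$, at a cost proportional to the added trace.

**Lemma 8.** *For $\omega\ge0$, $0<t\le1$ and $\ell=\log(e/t)$,*
$$d_i\le(1+t)\,\chi\big(X_i;E_i(\rho+\omega),\rho+\omega\big)+C(md)_i+C\ell\operatorname{Tr}\omega.$$

*Proof.* By continuity assume $\omega>0$. Abbreviate
$$D_k(\tau)=D_k(\tau\|\sigma)=D(\tau\|E_k\tau)-\operatorname{Tr}\tau(\log\sigma-\log E_k\sigma).$$
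This function is convex and homogeneous, hence subadditive. By $\omega\le q^2E_k\omega$, (3) and operator monotonicity of the logarithm, both $D(\omega\|E_k\omega)$ and $D_k(\omega)$ are at most $C\operatorname{Tr}\omega$. Thus
$$D_k(\rho+\omega)\le d_k+C\operatorname{Tr}\omega.\tag{11}$$

For a reverse bound, note that for $u>0$,
$$\frac{d^2}{du^2}\operatorname{Tr}(\rho+u\omega)\log(\rho+u\omega)=\int_0^\infty\operatorname{Tr}\big[\omega(\rho+u\omega+r)^{-1}\big]^2dr\le\int_0^\infty\operatorname{Tr}\omega^2(u\omega+r)^{-2}dr=\frac{\operatorname{Tr}\omega}u.$$
The remaining terms of $D_i(\rho+u\omega)$ are concave or linear in $u$. So $D_i(\rho+u\omega)-(\operatorname{Tr}\omega)\,u\log u$ is concave on $[0,\infty)$. Compare its values at $0$, $1$ and $1+1/t$, and use $D_i\ge0$. This gives
$$d_i\le(1+t)\big(D_i(\rho+\omega)+\ell\operatorname{Tr}\omega\big).\tag{12}$$

Apply Lemma 7 to $\rho+2\omega$, and then use (χ2) and (11):
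$$D_i(\rho+2\omega)\le\chi\big(X_i(\rho);E_i(\rho+\omega),\rho+\omega\big)+4\chi\big(X_i(\omega);E_i\omega,\omega\big)+C(md)_i+C\operatorname{Tr}\omega.$$
By (χ4),
$$\chi(X_i(\omega);E_i\omega,\omega)\le2D(\omega\|E_i\omega)+2\|c_i\|^2\operatorname{Tr}\omega\le C\operatorname{Tr}\omega.$$
Now apply (12) with $2\omega$ in place of $\omega$. ∎

## 4. Interpolation by the Gibbs sampler

We now express an increment of a marginal through increments of the full system. For $U\subseteq\Lambda$, let $c_i^U$, $X_i^U$ and $d_i^U$ be the objects associated with the pair $(E_U\rho,E_U\sigma)$. They vanish for $i\in U$.

**Lemma 9.** *Let $M=\sum_{r\ge1}(2m)^r$.*

*(a) For every $U$, the matrix $M$ is an influence matrix for $E_U\sigma$, of size $4\varepsilon$. Also $\|c_i^U-c_i\|\le2\sum_{k\in U}m_{ik}$.*

*(b) For $i\notin U$ and $V=U\cup\{i\}$,*
$$X_i^U=E_UX_i+\sum_{P,Q}z_{P,Q}\,E_V\big(X_{j(Q)}Q\big)P .\tag{13}$$
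*Here $P$ runs over the Weyl unitaries at $i$, $Q$ runs over the strings meeting $V$, and $j(Q)$ is a site of $Q$ in $V$. For every $k$, the scalars $z_{P,Q}$ satisfy*
$$\sum_{P,Q:\ k\in Q\text{ or }k=i}2^{|Q|+1}|z_{P,Q}|\le M_{ik}.\tag{14}$$

*Proof.* The claims in (a) are immediate for $i\in U$, so let $i\notin U$. For each string $Q$ meeting $V$, fix a site $j=j(Q)$ of $Q$ in $V$ and put
$$SQ=E_j\big((1+c_j)Q\big)=E_j(c_jQ).$$
Put $SQ=0$ for the other strings, and extend $S$ linearly. Thus $S$ resamples a site of $V$ on which the observable still depends.

*Contraction.* The definition gives $\|SQ\|_*\le\varepsilon2^{|Q|}$ and
$$|SQ|_k\le2^{|Q|}\Big(\varepsilon1_{k\in Q}+\sum_{j\in Q}m_{jk}\Big).$$
Hence $\|Sb\|_*\le\varepsilon\|b\|_*$ and, as row vectors, $|Sb|\le|b|(\varepsilon+m)$. So $\bar b=\sum_{r\ge0}S^rb$ satisfies
$$\|\bar b\|_*\le2\|b\|_*,\qquad |\bar b|\le|b|(1-\varepsilon-m)^{-1}\le2|b|\sum_{r\ge0}(2m)^r.\tag{15}$$

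*Telescoping.* If $Q$ meets $V$, the identity $\rho=X_j+(E_j\rho)(1+c_j)$ gives
$$E_V(\rho Q)=E_V(X_{j(Q)}Q)+E_V(\rho\,SQ).$$
Otherwise $E_V(\rho Q)=(E_V\rho)Q$. Iterating, and using $S^rb\to0$, we obtain for every $b$
$$E_V(\rho b)=(E_V\rho)\,E_V\bar b+\sum_{Q\text{ meets }V}\hat{\bar b}(Q)\,E_V(X_{j(Q)}Q).\tag{16}$$

Write $c_i=\sum_{P\ne1}b_PP$, where $P$ is at $i$ and $b_P$ acts trivially at $i$. Then
$$2\sum_P|b_P|_k\le m_{ik},\qquad 2\sum_P\|b_P\|_*\le m_{ii}.$$
Let $z_{P,Q}$ be the coefficient of $Q$ in $\bar b_P$. By (15), the bound (14) holds even when $Q$ runs over all strings. For $k=i$ use the first bound in (15), and for $k\ne i$ use the second.

Now insert (16) into
$$E_UX_i=E_U\rho-E_V\rho-\sum_PE_V(\rho b_P)P.$$
For $\rho=\sigma$ all the $X_j$ vanish, and we find
$$c_i^U=\sum_P(E_V\bar b_P)P.$$
For general $\rho$ we then find (13). The formula for $c_i^U$ and (14) give $|c_i^U|_k\le M_{ik}$.

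Finally, put $b_P^\circ=b_P-E_Vb_P$. Then $E_V\bar b_P-b_P=E_V\overline{b_P^\circ}-b_P^\circ$. Its norm is at most $3\|b_P^\circ\|_*\le3\sum_{k\in U}|b_P|_k$. Summing over $P$ completes (a). ∎

### Proof of Theorem 5

Fix $i\notin U$ and put $\tau=E_U\rho$. Let $Y_{P,Q}=E_V(X_{j(Q)}Q)P$.

Start from $a_{j(Q)}$ and apply (χ3) three times: multiply on the right by $Q$, apply $E_V$, and multiply on the right by $P$. Since $j(Q)\in V$, the result is
$$\chi\big(Y_{P,Q};\,E_i\tau,\,E_i(Q^*\tau Q)\big)\le a_{j(Q)}.$$

The operator $E_i(Q^*\tau Q)$ is an average of operators $W^*\tau W$, where $W$ is a string supported on $i$ and the sites of $Q$. By Lemma 9(a), we may apply Lemma 6 to the pair $(\tau,E_U\sigma)$. It gives $\omega_Q\ge0$ with
$$E_i(Q^*\tau Q)\le2^{|Q|+2}(\tau+\omega_Q),\qquad \operatorname{Tr}\omega_Q\le6\sum_{k\in Q\text{ or }k=i}d_k^U.$$
By (χ1),
$$\chi(Y_{P,Q};E_i\tau,\tau+\omega_Q)\le2^{|Q|+2}a_{j(Q)}.$$

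Set $p=\sum|z_{P,Q}|$ and $\omega=\sum|z_{P,Q}|\,\omega_Q$. By (14), $p\le M_{ii}/2$ and $\operatorname{Tr}\omega\le3(Md^U)_i$.

Apply (χ2) to (13). Give the term $E_UX_i$ the weights $(1-p)(E_i\tau,\tau)$, and give the term $z_{P,Q}Y_{P,Q}$ the weights $|z_{P,Q}|(E_i\tau,\tau+\omega_Q)$. Using (χ3) for the first term, we get
$$\chi(X_i^U;E_i\tau,\tau+\omega)\le\frac{a_i}{1-p}+\sum_{P,Q}2^{|Q|+2}|z_{P,Q}|\,a_{j(Q)}\le a_i+3(Ma)_i.$$

Replacing $E_i\tau$ by $E_i(\tau+\omega)$ only decreases the left side. Apply Lemma 8 to $(\tau,E_U\sigma)$ and Lemma 7 to $(\rho,\sigma)$. We obtain the vector inequality
$$d^U\le(1+t)(1+3M)(1+Cm)\,d+C\ell M\,d^U,$$
which is trivial in the coordinates $i\in U$.

For small $\ell\varepsilon$, the matrix $(1-C\ell M)^{-1}$ exists and is nonnegative. Moreover, $(1-C\ell M)^{-1}(1+3M)(1+Cm)$ is the identity plus an $(\ell m)$-series. Enlarging $C$ proves the theorem. ∎

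### Proof of Theorem 1

With $U_i=\{1,\dots,i-1\}$, the following sum telescopes:
$$\sum_id_i^{U_i}=D(\rho\|\sigma)-D(E_\Lambda\rho\|E_\Lambda\sigma)=D(\rho\|\sigma\otimes\rho_R).$$
The column sums of $(1-C\ell m)^{-1}$ are at most $(1-C\ell\varepsilon)^{-1}$. Theorem 5 with $t=\varepsilon$ therefore gives (1) with $\Theta=1+C\varepsilon\log(1/\varepsilon)$. By Lemma 4 we may take $\varepsilon=C\eta$. The case $\eta=0$ follows by letting $\varepsilon\to0$. ∎

### Proof of Theorem 2(a)

Data processing gives $D(\Phi_i\rho\|\sigma\otimes\rho_R)\le D(\rho\|\sigma\otimes\rho_R)-d_i$. By convexity and Theorem 1, the channel $\Phi=\frac1n\sum_i\Phi_i$ contracts this relative entropy by the factor $1-1/(n\Theta)$. Apply convexity once more to
$$e^{tn(\Phi-\mathrm{id})}=e^{-nt}\sum_{r\ge0}\frac{(nt)^r}{r!}\Phi^r.\qquad∎$$

### Proof of Theorem 3

Put $\rho=E_{\Lambda\setminus(A\cup A'\cup B)}\sigma$ and $\varsigma=E_{A'}\rho$. Then
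$$I(A:A'|B)_\sigma=D(\rho\|\varsigma)-D(E_A\rho\|E_A\varsigma).\tag{17}$$
By Lemmas 4 and 9(a), a single $J$-series $K$ is an influence matrix for both $\rho$ and $\varsigma$.

For the pair $(\rho,\varsigma)$ we have $X_k=(E_k\rho)\big(c_k(\rho)-c_k(\varsigma)\big)$. Lemma 9(a), with $\rho$ in the role of $\sigma$, gives
$$\|c_k(\rho)-c_k(\varsigma)\|\le2(K1_{A'})_k\le1 .$$
Hence $a\le2K1_{A'}$ by (χ4), and $d\le2(1-CK)^{-1}K1_{A'}$ by Lemma 7.

Telescope (17) over the sites of $A$ and apply Theorem 5 to $(\rho,\varsigma)$ with $t=1$. This bounds (17) by $\sum_{i\in A}(K'1_{A'})_i$ for a $J$-series $K'$. ∎

## 5. The CKG samplers: proof of Theorem 2(b)

Let $\sigma$ be the Gibbs state and take $m=K$ from Lemma 4. For a faithful state $\rho$, put
$$\mathcal I=-\frac d{du}D(e^{u\mathcal L}\rho\|\sigma)\Big|_{u=0}.$$
The evolution preserves faithfulness and fixes $\rho_R$. By Theorem 1 and Grönwall's inequality, it suffices to prove
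$$\sum_id_i\le C\,\mathcal I.\tag{18}$$

**Step 1: entropy production.** We have
$$\langle x,Gx\rangle=\operatorname{Tr}\rho-\min_z\big\{\operatorname{Tr}\rho(1-z)^*(1-z)+s^{-1}\operatorname{Tr}\sigma zz^*\big\},$$
and the minimum is attained at $z=x$. Since $\mathcal L\sigma=0$, minus the derivative of this quantity along the evolution is
$$\operatorname{Tr}(\mathcal L\rho)\,y^*y=\operatorname{Tr}\rho\,\mathcal L^\dagger(y^*y)+s^{-1}\operatorname{Tr}\sigma\,\mathcal L^\dagger(xx^*).$$
This is $O(\min(s,s^{-2}))$, locally uniformly in time, because $\operatorname{Tr}\mathcal L\rho=0$. By (8), its integral against $ds/s$ is $\mathcal I$.

Apply the Lindblad identity
$$\mathcal L^\dagger(Z^*Z)=(\mathcal L^\dagger Z)^*Z+Z^*\mathcal L^\dagger Z+\sum_P\int\gamma(\nu)\,[P_\nu,Z]^*[P_\nu,Z]\,d\nu$$
with $Z=y$ and with $Z=x^*$. The terms containing $\mathcal L^\dagger Z$ add up to the derivative of the minimized functional in the direction $\mathcal L^\dagger x$, which is zero. Therefore
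$$\mathcal I=\sum_P\int\gamma(\nu)\Big(\|[P_\nu,x]\|_\rho^2+\mathcal E(P_\nu^*)\Big)d\nu.$$

Let $g$ be the multiple of $e^{-t^2}(\sin t)/t$ with integral 1, and put $L_P=\int g(t)P(t)\,dt$. Then $L_P$ is a fixed multiple of $\int_{-1}^1P_\nu\,d\nu$. The family $(L_P)$ is closed under adjoints up to phases, and $\gamma\ge e^{-2}$ on $[-1,1]$. Cauchy–Schwarz gives
$$\sum_P\Big(\|[L_P,x]\|_\rho^2+\mathcal E(L_P)\Big)\le C\,\mathcal I.\tag{19}$$

**Step 2: a functional with a product rule.** Define
$$\nabla B=B\rho-\rho B^\sigma,\qquad N(X)=\inf_{\omega\ge0}\big\{\chi(X;\rho+\omega,\rho+\omega)+\operatorname{Tr}\omega\big\},\qquad \Psi(B)=\mathcal E(B)+N(\nabla B).$$
Each $\varphi\in\{\mathcal E,N,\Psi\}$ is finite and convex, and satisfies $\varphi(zB)\le\max(|z|,|z|^2)\varphi(B)$. Hence
$$\varphi\Big(\sum_jz_jB_j\Big)\le\max\Big(1,\sum_j|z_j|\Big)\sum_j|z_j|\,\varphi(B_j),\tag{20}$$
and likewise for integrals.

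For $\varphi\in\{\mathcal E,\Psi\}$, write
$$\varphi_k(t)=\sum_{P\text{ at }k}\varphi(P(t)),\qquad u_\varphi(t)=\sum_k\varphi_k(t).$$

Let $W=Q(t)$ for a string $Q$. Since $\sigma$ commutes with $H$, (3) gives $W^*\sigma W\le2^{|Q|}\sigma$. The proof of Lemma 6(a) then gives
$$\mathcal E(W)\le2^{|Q|}\sum_{k\in Q}\mathcal E_k(t).$$
Let $\omega_W$ be the operator from Lemma 6(b). Given $\omega\ge0$, put $\omega'=\omega+W^*\omega W+\omega_W$. Both $\rho+\omega$ and $W^*(\rho+\omega)W$ are at most $2^{|Q|+1}(\rho+\omega')$. By (χ1) and (χ3),
$$\max\{N(XW),\,N(W^*X)\}\le2^{|Q|+1}N(X)+\sum_{k\in Q}\mathcal E_k(t).$$
Together with (20), this shows that whenever $\|b\|_*\le C$,
$$\mathcal E(b(t))\le C\sum_k|b|_k\,\mathcal E_k(t),\qquad N(Xb(t))+N(b(t)X)\le CN(X)+C\sum_k|b|_k\,\mathcal E_k(t).\tag{21}$$

We have $\nabla(BB')=B\,\nabla B'+(\nabla B)B'^\sigma$. Apply this to the single-site factors of $Q(t)$, and use (21), (2) and Lemma 4. For $|Q|\le\kappa$ and $\varphi\in\{\mathcal E,\Psi\}$ we get
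$$\varphi(Q(t))\le C\sum_{j\in Q}\sum_k(\delta_{jk}+K_{jk})\,\varphi_k(t).$$
For $P$ at $i$, the commutator $[H,P]$ is a combination of strings with $|Q|\le\kappa$. Its coefficients have total modulus at most $2\eta$. Those of the strings containing $j$ have total modulus at most $2J_{ij}$. Therefore
$$\sum_P\varphi\big([H,P](t)\big)\le C\eta\,u_\varphi(t).\tag{22}$$

**Step 3: removing the time average.** We claim that for $\varphi\in\{\mathcal E,\Psi\}$,
$$u_\varphi(t)\le12\cdot3^{|t|}\sum_P\varphi(L_P).\tag{23}$$
Use $P(r)=P(t)+\mathrm i\int_t^r[H,P](r')\,dr'$ together with (20) and (22):
$$\sup_{|r-t|\le1}u_\varphi(r)\le2u_\varphi(t)+C\eta\sup_{|r-t|\le1}u_\varphi(r).$$
For small $\eta$ the supremum is at most $3u_\varphi(t)$. Hence $u_\varphi(t)\le3^{|t|+1}u_\varphi(0)$.

Next, $L_P-P=\int h(r)[H,P](r)\,dr$ for a function $h$ with $|h(r)|\le\int_{|t|\ge|r|}|g(t)|\,dt$. This function has Gaussian tails, so
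$$u_\varphi(0)\le2\sum_P\varphi(L_P)+C\eta\int|h(r)|\,u_\varphi(r)\,dr\le2\sum_P\varphi(L_P)+C\eta\,u_\varphi(0).$$
Absorbing the last term proves (23).

**Step 4: conclusion.** By (19) and (23), $u_{\mathcal E}(t)\le C3^{|t|}\mathcal I$. Since $L_P^\sigma=\int g(t)P^\sigma(t)\,dt$, estimates (20), (21) and Lemma 4 give
$$\sum_P\mathcal E(L_P^\sigma)\le C\,\mathcal I.$$

For every $B$, the relations $\sigma B^\sigma=B\sigma$ and $\sigma x=sy\rho$ yield
$$y\,\nabla B=s^{-1}\sigma[B^\sigma,x]+[B,x]\rho.$$
By (7) and (5),
$$N(\nabla B)\le\chi(\nabla B;\rho,\rho)=\|y\nabla B\|_-^2\le\mathcal E(B^\sigma)+\|[B,x]\|_\rho^2.$$
Taking $B=L_P$ and using (19), we find $\sum_P\Psi(L_P)\le C\mathcal I$. By (23), $u_\Psi(0)\le C\mathcal I$.

Finally, $q^{-2}\sum_{P\text{ at }i}(\nabla P)P^*=E_i\rho-\rho\,\sigma^{-1}E_i\sigma$. Therefore
$$X_i=-q^{-2}\sum_{P\text{ at }i}(\nabla P)\,P^*(1+c_i).$$
By (20) and (21), $\sum_iN(X_i)\le Cu_\Psi(0)\le C\mathcal I$.

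Lemma 8 with $t=1$, together with $E_i(\rho+\omega)\ge q^{-2}(\rho+\omega)$, gives
$$d_i\le CN(X_i)+C(md)_i.$$
Sum over $i$ and absorb $C\sum_i(md)_i\le C\eta\sum_id_i$ into the left side. This proves (18). ∎
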